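\documentclass{amsart}

\usepackage{amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\rt}{\varnothing}
\newcommand{\pgfprec}{\preceq_{\text{pgf}}}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Open Question}

\begin{document}

\title{A dichotomy for the frog model on nonamenable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Frog model, transience, recurrence, sharp phase transition, nonamenable group}
\subjclass[2020]{60K35, 60J10, 60B15}

\begin{abstract}
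In the \emph{frog model}, random walks wake sleeping particles, which then start random walks of their own. We show that on any nonamenable Cayley graph, with i.i.d.\ particle counts of finite mean, the model has only two possible behaviors. Either the expected number of visits to the root is finite, or the root is visited at a linear rate and the visited set contains a linearly growing ball. The second behavior is stable under small changes to the initial distribution.

In particular, there is no weakly recurrent phase, and the transition in the Poisson model is discontinuous: at the critical density, the expected number of visits to the root is still finite. The results hold on all nonamenable unimodular transitive graphs.
\end{abstract}

\maketitle

\section{Introduction}

Fix an infinite connected graph $G$ of bounded degree with a root $\rt$, and a distribution $\pi$ on the nonnegative integers. We always assume that $\pi$ has finite, positive mean. The frog model with i.i.d.-$\pi$ initial conditions begins with one frog awake at $\rt$ and $\eta(x)$ frogs asleep at each other vertex $x$, the counts being independent with law $\pi$. Frogs that are awake perform independent simple random walks in discrete time, and the first visit to a vertex wakes every frog there. Write $\tau(x)$ for the time of the first visit to $x$, write $I_t=\{x:\tau(x)\le t\}$ for the visited set, and let $V_t$ count the visits to $\rt$ up to time $t$. The model is \emph{recurrent} if $V_\infty=\infty$ a.s.\ and \emph{transient} if $V_\infty<\infty$ a.s.

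On Euclidean lattices the model is recurrent, and $I_t$ grows linearly \cite{TW,AMP,AMPR}. On the rooted $b$-ary tree $\TT_b$ there is a phase transition. Hoffman, Johnson, and Junge proved that with one frog per site the model is recurrent for $b=2$ and transient for $b\geq5$ \cite{HJJ1}, and that with $\Poi(\mu)$ frogs per site it passes from transience to recurrence at a critical density \cite{HJJ2}. This density is of order $b$ \cite{JJ1}. The comparison theorem of Johnson and Junge \cite{JJ2} carries such results from one initial distribution to another.

Much less has been established about the phases themselves. The simulations in \cite{HJJ1} suggested a third, \emph{weakly recurrent} phase, in which the root is visited infinitely often but ever more rarely. In \cite{HJJ3} it is shown that for $\mu\ge5b^2$ the count $V_t$ grows linearly and $I_t$ contains a linearly growing ball, and it is asked whether a weakly recurrent phase with sublinear growth occurs at lower densities. The behavior at criticality is raised as a problem in \cite{HJJ4}.

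The proofs in these papers rest on the recursive structure of the tree. For general transitive graphs there is the zero--one law of Kosygina and Zerner \cite{KZ}. Hermon conjectured a phase transition on nonamenable graphs \cite{Hermon}, and Michelen and Rosenberg proved that transient and recurrent phases exist on nonamenable trees of bounded degree \cite{MR}. Sharpness on transitive graphs is known for a different transition, the survival of frogs with finite lifetimes \cite{ADHS}.

\subsection*{Statement of main theorems}

A graph is \emph{nonamenable} if the spectral radius $\rho(G)$ of its simple random walk is less than $1$. Unimodularity is recalled in Section~\ref{sec:background}; all Cayley graphs are unimodular. Let $B(x,r)$ be the ball of radius $r$ around $x$.

\begin{thm}\label{thm:main}
Let $G$ be a nonamenable unimodular transitive graph. For the frog model on $G$ with i.i.d.-$\pi$ initial conditions, exactly one of the following holds.
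\begin{enumerate}[(a)]
\item $\E V_\infty<\infty$.
\item There are $c,C>0$ such that for all $t\geq 0$,
\[
  \P\bigl[B(\rt,ct)\subseteq I_t\text{ and }V_t\ge ct\bigr]\ge1-Ce^{-ct}.
\]
\end{enumerate}
\end{thm}

Both growth rates in (b) have the best possible order, since $I_t\subseteq B(\rt,t)$ and $\E V_t=O(t)$.

The second theorem says that recurrence is an open condition. Transitive graphs $G_n$ \emph{converge locally} to $G$ if, for each $r$, the balls of radius $r$ in $G_n$ and $G$ are isomorphic as rooted graphs for all large $n$.

\begin{thm}\label{thm:open}
Let $G_n$ and $G$ be nonamenable unimodular transitive graphs such that $G_n\to G$ locally and $\sup_n\rho(G_n)<1$. Let $\pi_n\to\pi$ weakly. If the i.i.d.-$\pi$ frog model on $G$ is recurrent, then so is the i.i.d.-$\pi_n$ frog model on $G_n$ for all large $n$.
\end{thm}

In place of a tree recursion, we use the fact that random sets built from independent data on a nonamenable graph inherit its spectral gap \cite{KT,LN}. In the transient case, this forces a random walk to make frequent visits to places from which few frogs are woken, and a mass transport then bounds $\E V_\infty$. In the recurrent case, it shows that a walk soon leaves the rare places where the process is slow. Frogs woken farther along the walk then come back and overrun the slow region. Iterating this gives a finite-size criterion for recurrence. Bootstrapping from returning frogs goes back to \cite{HJJ1}, and the openness in Theorem~\ref{thm:open} is similar in spirit to the proof of nonuniqueness at $p_u$ for percolation on Kazhdan groups \cite{LS}.

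\subsection*{Applications}

Together the two theorems give the phase diagram of the Poisson model, including the critical point.

\begin{cor}\label{cor:poisson}
Let $G$ be a nonamenable unimodular transitive graph. There is $\mu_c\in(0,\infty)$ such that the frog model with $\Poi(\mu)$ frogs per site satisfies (a) for $\mu\le\mu_c$ and (b) for $\mu>\mu_c$. In particular, the critical model is transient, and $\E V_\infty$ is bounded over $\mu\leq\mu_c$.
\end{cor}

The rooted tree $\TT_b$ is not transitive, but our results pass to it.

\begin{cor}\label{cor:tree}
For $b\ge2$ and any $\pi$, the frog model on $\TT_b$ satisfies whichever of (a) and (b) holds on the $(b+1)$-regular tree.
\end{cor}

So the weakly recurrent phase asked about in \cite{HJJ3} does not exist for any $\pi$, and Corollary~\ref{cor:poisson} holds on $\TT_b$. By \cite{HJJ1}, the model with one frog per site on the binary tree satisfies (b).

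Write $\pi\pgfprec\pi'$ if $\sum_k\pi(k)s^k\ge\sum_k\pi'(k)s^k$ for all $s\in(0,1)$. The comparison theorem of \cite{JJ2} shows that recurrence passes from $\pi$ to $\pi'$ in this case. It now transfers quantitative information too.

\begin{cor}\label{cor:pgf}
Let $G$ be $\TT_b$ or a nonamenable unimodular transitive graph, and let $\pi\pgfprec\pi'$. If $\pi$ is recurrent, then $\pi'$ satisfies (b). If $\pi'$ is transient, then $\pi$ satisfies (a). In particular, (b) holds with $k$ frogs per site for every integer $k>\mu_c$.
\end{cor}

Johnson and Junge \cite{JJ2} asked whether the $d$-regular tree is the most transient $d$-regular graph. Theorem~\ref{thm:open} gives a partial answer.

\begin{cor}\label{cor:girth}
For each $d\ge3$, $\rho<1$, and $\pi$, there is $g_0$ with the following property. If the i.i.d.-$\pi$ frog model is transient on some $d$-regular unimodular transitive graph with girth at least $g_0$ and spectral radius at most $\rho$, then it is transient on the $d$-regular tree.
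\end{cor}

\subsection*{Questions}

Unimodularity enters both halves of our proof.

\begin{question}
Does Theorem~\ref{thm:main} hold on nonunimodular transitive graphs?
\end{question}

In the transient phase we control only the first moment.

\begin{question}
For Poisson initial conditions with $\mu\le\mu_c$, does $V_\infty$ have an exponential tail?
\end{question}

Linear growth of $V_t$ is the notion of strong recurrence used in \cite{HJJ3}. The original notion in \cite{HJJ1} concerns individual times, which our method does not address.

\begin{question}
In case (b), is the probability that the root is occupied at time $2t$ bounded away from zero?
\end{question}

\section{Background material on graphs and passage times}\label{sec:background}

Unless stated otherwise, $G$ is a unimodular transitive graph of degree $d$. We fix $\rho\in[\rho(G),1)$ and $0<p\le\P[\eta(x)\ge1]$, and we write $|x|=\dist(\rt,x)$. The positive constants $c,C$ may change from line to line. Let $Q$ be the transition matrix of simple random walk and $g=\sum_{n\ge0}Q^n$ the Green function. Both are symmetric, with norms on $\ell^2(G)$ at most $\rho$ and $1/(1-\rho)$. We often use the bounds
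\begin{equation}\label{eq:basic}
 Q^n(x,y)\le\rho^n,\qquad g(x,y)\le\frac{\rho^{\dist(x,y)}}{1-\rho},\qquad |B(x,r)|\le d^{r+1}.
\end{equation}
Unimodularity is equivalent to the \emph{mass transport principle} \cite{BLPS}: if $F\colon G\times G\to[0,\infty]$ is invariant under the diagonal action of the automorphism group, then $\sum_xF(\rt,x)=\sum_xF(x,\rt)$.

The \emph{environment} $\omega$ consists of an i.i.d.-$\pi$ number of frogs at every vertex, including the root, together with their independent paths. A \emph{chain} from $x$ to $y$ is a sequence $x=x_0,\dots,x_m=y$ such that some frog from $x_{i-1}$ is at $x_i$ after $s_i$ steps. Its duration is $\sum s_i$. Let $T(x,y)$ be the least duration of such a chain, with $T(x,x)=0$. This satisfies the triangle inequality. For a set $S$, put $T(S,z)=\min_{y\in S}T(y,z)$. We say that $S$ \emph{wakes $S'$ in time $t$} if $T(S,z)\le t$ for all $z\in S'$.

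Let $X$ be a simple random walk independent of all frogs. We write $P_x$ and $E_x$ for probability and expectation over $X$ alone, started from $x$. Under $\P$ it starts from $\rt$. Define
\[
 h_t(x,z)=P_x\bigl[s+T(X_s,z)\le t\text{ for some }s\ge0\bigr],\qquad h(x,z)=\lim_{t\to\infty}h_t(x,z).
\]
The frog model is obtained by replacing the frogs at $\rt$ with a single one, so $\P[\tau(z)<\infty]\le\E h(\rt,z)$. The triangle inequality and the Markov property give
\begin{equation}\label{eq:h}
 h_{t+s}(x,z)\ge h_t(x,y)\ \text{ if }T(y,z)\le s,\qquad
 h_{k+t}(x,z)\ge\sum_yQ^k(x,y)h_t(y,z).
\end{equation}

Call $f(x)=f(\omega,x)$ \emph{equivariant} if it is unchanged when an automorphism is applied to both $\omega$ and $x$. Set $\|f\|^2=\E f(\rt)^2$. If $f$ is equivariant, then so is $Qf$, and the two have the same mean. The next lemma is a form of the known spectral gap for Bernoulli shifts \cite{KT,LN}. A proof in our setting is in the appendix.

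\begin{lemma}\label{lem:gap}
If $f$ is equivariant and square integrable with mean zero, then $\|Qf\|\le\rho\|f\|$.
\end{lemma}

We also need the Efron--Stein and bounded differences inequalities (see \cite{BLM}). If $Y$ is a function of finitely many independent variables, and changing the $v$th one changes $Y$ by at most $c_v$, then for $a>0$,
\begin{equation}\label{eq:bdd}
 \Var Y\le\sum_vc_v^2,\qquad \P[Y>\E Y+a]\le\exp\Bigl(-2a^2\Big/\sum_vc_v^2\Bigr).
\end{equation}

The last tool says that many chances to hit a target are unlikely all to fail.

\begin{lemma}\label{lem:explore}
Examine a finite or infinite sequence of distinct vertices $y_1,y_2,\dots$ in turn. Suppose that the decision to continue, the vertex $y_i$, and a set $\Gamma_i$ of paths from $y_i$ are determined by the frogs at $y_1,\dots,y_{i-1}$. Let $\psi_i=P_{y_i}[X\in\Gamma_i]$. For $m\in[0,\infty]$, the probability that $\sum_i\psi_i\ge m$ while no frog at any $y_i$ has its path in $\Gamma_i$ is at most $e^{-pm}$.
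\end{lemma}

\begin{proof}
Let $\xi_i$ indicate that some frog at $y_i$ has its path in $\Gamma_i$. Its conditional mean given the past is at least $p\psi_i$. Hence $\prod_{i\le n}(1-\xi_i)e^{p\psi_i}$ is a nonnegative supermartingale, and its limit has mean at most $1$.
\end{proof}

Listing the visited vertices in order of first visit, with ties broken by a fixed rule, meets the hypothesis of this lemma. Indeed, the next vertex and its time of first visit depend only on frogs woken earlier.

\section{Proof of the main theorems}

Let $A(X)=\{z:T(X_s,z)<\infty\text{ for some }s\}$ be the set woken by $X$. We split the proof according to the following variant of the zero--one law in \cite{KZ}.

\begin{lemma}\label{lem:01}
The probability that $A(X)=G$ is $0$ or $1$. If it is $0$, then $\sum_{z\in A(X)}g(\rt,z)<\infty$ a.s.
\end{lemma}

\begin{proof}
The events $\mathcal A_n=\{A(X_{n+\cdot})=G\}$ decrease in $n$ and have equal probabilities, so they coincide a.s. Thus $f(x)=P_x[A(X)=G]$ satisfies $f=Qf$, and it is a.s.\ constant by Lemma~\ref{lem:gap}. The conditional probability of $\mathcal A_0$ given $\omega,X_0,\dots,X_n$ is $f(X_n)$. By L\'evy's zero--one law, the constant is $0$ or $1$.

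Now fix $z$, condition on $X$, and examine $A(X)$ in order of first visit. A walk from $y$ hits $z$ with probability at least $d^{-|z|}g(y,\rt)/g(\rt,\rt)$. By Lemma~\ref{lem:explore} with $m=\infty$, divergence of the sum in the statement a.s.\ implies $z\in A(X)$. This holds for every $z$.
\end{proof}

\subsection{The transient case}

\begin{prop}\label{prop:transient}
If $\P[A(X)=G]=0$, then $\sum_zg(\rt,z)\,\E h(\rt,z)<\infty$ and $\E V_\infty<\infty$.
\end{prop}

\begin{proof}
Let $M(x)=\sum_zg(x,z)h(x,z)$. We first show that $M(\rt)$ is finite with positive probability, and then that it has finite mean. Put $U(z)=\{y:T(y,z)<\infty\}$, so that $h(x,z)$ is the probability that a walk from $x$ hits $U(z)$. Define
\[
 e(x,z)=\1\{x\in U(z)\}\,P_x[X_n\notin U(z)\text{ for all }n\ge1].
\]
Decomposing a walk from $z$ at its last visit to $U(z)$ gives $\sum_xg(z,x)e(x,z)\le1$. By mass transport,
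\begin{equation}\label{eq:lastexit}
 \sum_zg(\rt,z)\,\E e(\rt,z)\le1.
\end{equation}

\emph{Step 1: $e(\rt,\rt)>0$ with positive probability.} The set $A(X)$ is connected, contains $\rt$, and is not $G$. Hence there is a deterministic path $z,y_1,\dots,y_k=\rt$ such that, with positive probability, $A(X)$ contains every $y_i$ but not $z$. On this event $A(X)$ is disjoint from $U(z)$. A walk that follows the path and then follows $X$ therefore avoids $U(z)$ after time $0$. So $\E e(z,z)>0$. By transitivity, we can choose $\delta\in(0,1/2]$ so that $\mathcal E=\{e(\rt,\rt)\ge2\delta\}$ has positive probability. This event does not depend on the frogs at $\rt$.

\emph{Step 2: $M(\rt)<\infty$ a.s.\ on $\mathcal E$.} For $z\ne\rt$, let $U'(z)$ and $h'(z)$ be the values of $U(z)$ and $h(\rt,z)$ after deleting the frogs at $\rt$. Then $U(z)\subseteq U'(z)\cup U(\rt)$. Condition on the frogs away from $\rt$, and suppose that $\mathcal E$ holds and $h'(z)\le\delta$. With probability at least $ph'(z)$, a frog from $\rt$ hits $U'(z)$. In that case $\rt\in U(z)$ and $e(\rt,z)\ge2\delta-h'(z)\ge\delta$. Thus \eqref{eq:lastexit} gives
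\[
 \E\Bigl[\1_{\mathcal E}\sum_{z\ne\rt}g(\rt,z)h'(z)\1\{h'(z)\le\delta\}\Bigr]\le\frac1{p\delta}.
\]
If $h(\rt,z)\le\delta$, then $\rt\notin U(z)$, and so $h(\rt,z)=h'(z)$. The terms of $M(\rt)$ with $h(\rt,z)\le\delta$ therefore have a finite sum a.s.\ on $\mathcal E$.

For the other terms, let $Z=\sum_{z\in A(X)}g(\rt,z)$. By Lemma~\ref{lem:01}, for almost every $\omega$ there is a finite $a$ with $P_\rt[Z>a]\le\delta/2$. If $h(\rt,z)>\delta$, then $P_\rt[z\in A(X),\,Z\le a]\ge\delta/2$. Hence
\[
 \sum_zg(\rt,z)\1\{h(\rt,z)>\delta\}\le\frac2\delta E_\rt[Z;\,Z\le a]<\infty.
\]

\emph{Step 3: $\E M(\rt)<\infty$.} Choose $m$ so that $\Theta=\{x:M(x)\le m\}$ contains $\rt$ with positive probability. Let
\[
 J_n=\#\{0\leq j<n:X_j\in\Theta\},\qquad\Lambda=\sup\{n:X_n\in U(\rt)\}.
\]
Given $\omega$ and $X_n=x$, the event $\Lambda\ge n$ has probability $h(x,\rt)$. Summing over $n$ and applying mass transport,
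\begin{equation}\label{eq:Lambda}
 \E J_{\Lambda+1}=\E[M(\rt);\,\rt\in\Theta]\le m,\qquad\E[\Lambda+1]=\E M(\rt).
\end{equation}
We compare these by the usual estimate for walks on expanders. Let $D$ be multiplication by $2^{-\1_\Theta}$, acting on equivariant functions. If $\|f\|=1$ and $f_0=f-\E f(\rt)$, then Lemma~\ref{lem:gap} gives both
\[
 \|DQf\|^2\le1-(1-\rho^2)\|f_0\|^2\qquad\text{and}\qquad\|DQf\|\le\|D1\|+\|f_0\|.
\]
Since $\|D1\|<1$, the operator $DQ$ has norm less than $1$. So $\E2^{-J_n}=\E[(DQ)^n1(\rt)]$ decays exponentially. For small $c$, it follows that $N=\sup\{n:J_n\le cn\}$ has finite mean. As $\Lambda+1\le N+J_{\Lambda+1}/c$, we get $\E M(\rt)<\infty$ from \eqref{eq:Lambda}.

Finally, $\tau(z)$ is independent of the frogs at $z$. Therefore $\E V_\infty\le g(\rt,\rt)+\E\eta(\rt)\cdot\E M(\rt)<\infty$.
\end{proof}

\subsection{A finite-size criterion}

The criterion rests on two lemmas. The first says that once a walk from $x$ spends a long time among visited vertices, the vertices near $x$ are soon visited.

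\begin{lemma}\label{lem:forward}
Let $S$ be a finite set, let $\dist(x,z)\le\ell$, and let $S_t=\{y:T(S,y)\le t\}$. For any integer $K\geq 1$,
\[
 \P\Bigl[\sum_{j<K}Q^j(x,S_t)\ge K/2,\ T(S,z)>t+K+\ell\Bigr]\le\exp\bigl(-p(1-\rho)d^{-\ell}K/2\bigr).
\]
\end{lemma}

\begin{proof}
A walk from $y$ hits $x$ within $K$ steps with probability at least $\sum_{j<K}Q^j(y,x)/g(x,x)$. So it hits $z$ within $K+\ell$ steps with probability at least $(1-\rho)d^{-\ell}\sum_{j<K}Q^j(x,y)$. Examine $S_t$ in order of $T(S,\cdot)$ and apply Lemma~\ref{lem:explore}.
\end{proof}

The second says that if an extra walk from $x$ is likely to wake $z$, then some actual frog very near $x$ does so.

\begin{lemma}\label{lem:backward}
For all vertices $x,z$ and integers $r,t\ge0$,
\[
 \P\bigl[h_t(x,z)\ge1/4,\ T(B(x,r),z)>t\bigr]\le\exp(-p\rho^{-r}/4).
\]
\end{lemma}

\begin{proof}
Let $S=B(x,r)$, and let $h'_t$ be $h_t$ computed without the frogs in $S$. Suppose that $T(S,z)>t$. Then no chain to $z$ of duration at most $t$ starts in $S$ or uses a frog from $S$. Since $X_0,\dots,X_r\in S$ for a walk from $x$,
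\[
 h_t(x,z)\le\sum_yQ^r(x,y)h'_t(y,z)\le\rho^r\sum_{y\in S}h'_t(y,z).
\]
So on the event in the statement, $\sum_{y\in S}h'_t(y,z)\ge\rho^{-r}/4$. Given the frogs outside $S$, the paths from $y\in S$ counted by $h'_t(y,z)$ form a fixed set, and a frog at $y$ with such a path forces $T(y,z)\le t$. Apply Lemma~\ref{lem:explore} conditionally.
\end{proof}

Define $\gamma\in(0,1)$ by $d^{\gamma}=2^{1/8}$. Given an integer $L\geq 1$, set
\[
 L_n=2^nL,\qquad r_n=\lfloor\gamma n\rfloor-2.
\]
For large $n$, call $x$ \emph{$n$-fast} if $B(x,r_n)$ wakes $B(x,r_n+2)$ in time $L_n$. This depends only on the frogs in $B(x,r_n+L_n)$.

\begin{prop}\label{prop:criterion}
There are $R<\infty$ and $\delta>0$, depending only on $d$, $\rho$, and $p$, with the following property. If
\begin{equation}\label{eq:criterion}
 \P\bigl[h_L(\rt,z)<1/2\text{ for some }z\in B(\rt,R)\bigr]<\delta
\end{equation}
for some $L$, then for all large $n$ and all $x$,
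\begin{equation}\label{eq:fast}
 \P[x\text{ is not $n$-fast}]\le2^{1-3n/2}.
\end{equation}
\end{prop}

\begin{proof}
Let $\alpha_n=\frac14+\frac1{4(n+1)}$. Call $x$ \emph{$n$-good} if $h_{L_n}(x,z)\ge\alpha_n$ for all $z\in B(x,\gamma n)$. We will show that
\begin{equation}\label{eq:good}
 \P[\rt\text{ is not $n$-good}]\le2^{-3n/2}
\end{equation}
for all $n\geq 0$. Then \eqref{eq:fast} follows from Lemma~\ref{lem:backward} and a union bound over $z$.

In this proof, constants depend only on $d$, $\rho$, and $p$. Let $n_0$ be a large such constant, and take $R=\gamma n_0$ and $\delta=2^{-3n_0/2}$. Then \eqref{eq:criterion} gives \eqref{eq:good} for $n\le n_0$. Suppose that \eqref{eq:good} holds up to some $n\ge n_0$, and put
\[
 i_0=\lceil n/10\rceil,\quad r=\lfloor\gamma i_0\rfloor-1,\quad k=\lfloor\gamma n\rfloor,\quad\ell=k+\lfloor\gamma(n+1)\rfloor,\quad K=\lceil2^{n/2}\rceil.
\]

\emph{Step 1: a cost function.} Let $\varphi(x)=2^{i-n}$, where $i$ is the least index in $[i_0,n)$ such that $x$ is $i$-good and $B(x,r)$ wakes $B(x,r+1)$ in time $L_i$. If there is no such index, let $\varphi(x)=1$. This function is equivariant. For $i_0\le i<n$, the induction hypothesis and Lemma~\ref{lem:backward} give
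\[
 \P[\varphi(\rt)>2^{i-n}]\le2^{-3i/2}+d^{r+2}\exp(-p\rho^{-r}/4)\le2^{1-3i/2}.
\]
Summing over $i$,
\begin{equation}\label{eq:moments}
 \E\varphi(\rt)\le C2^{-9n/10},\qquad\E\varphi(\rt)^2\le C2^{-3n/2}.
\end{equation}

\emph{Step 2: clear vertices wake their surroundings.} Let $\Phi=\sum_{j<K}Q^j\varphi$, and call $x$ \emph{clear} if $\Phi(x)\le1/4$. A walk from a clear vertex $x$ has $\sum_{j<K}\varphi(X_j)\le1/2$ with probability at least $1/2$. Along such a walk, $B(X_j,r)$ wakes $B(X_{j+1},r)$ in time $\varphi(X_j)L_n$. So $T(B(x,r),X_j)\le L_n/2$ for all $j<K$.

Apply Lemma~\ref{lem:forward} with $S=B(x,r)$ and $t=L_n/2$, noting that $d^\ell\le d\,2^{n/4}$. Outside an event of probability $C2^{n/4}\exp(-c2^{n/4})$, we obtain
\begin{equation}\label{eq:reach}
 T(B(x,r),z)\le L_n/2+K+\ell
\end{equation}
for all clear $x\in B(\rt,k)$ and all $z\in B(\rt,\gamma(n+1))$.

Assume this, fix such $x$ and $z$, and let $y\in B(x,r)$ attain the minimum in \eqref{eq:reach}. Since $\varphi(x)\le1/4$, the vertex $x$ is $i$-good for some $i\in[i_0,n-2]$. Thus $h_{L_n/4}(x,y)\ge\alpha_n$. We also have $k+3L_n/4+K+\ell\le L_{n+1}$, because $L_n\ge2^n$. The two parts of \eqref{eq:h} and Markov's inequality now give
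\[
 h_{L_{n+1}}(\rt,z)\ge\alpha_nP_\rt[X_k\text{ is clear}]\ge\alpha_n-2Q^k\Phi(\rt).
\]
Hence $\rt$ is $(n+1)$-good provided that $Q^k\Phi(\rt)\le\epsilon$, where $\epsilon=(\alpha_n-\alpha_{n+1})/2\ge c/n^2$.

\emph{Step 3: the gain from the spectral gap.} By \eqref{eq:moments}, the mean of $Q^k\Phi(\rt)$ is at most $C2^{-2n/5}\le\epsilon/2$. By Lemma~\ref{lem:gap}, its standard deviation is at most $\rho^k\|\varphi\|/(1-\rho)$. Chebyshev's inequality yields
\[
 \P[\rt\text{ is not $(n+1)$-good}]\le Cn^4\rho^{2k}2^{-3n/2}+C2^{n/4}\exp(-c2^{n/4}).
\]
This is at most $2^{-3(n+1)/2}$ if $n_0$ is large enough.
\end{proof}

\subsection{Linear growth}

We now turn the bound \eqref{eq:fast}, which is polynomial in the time $L_n$, into an exponential one. Transitivity is no longer needed. In this subsection $G$ is any infinite connected $d$-regular graph with $\rho(G)\le\rho<1$. We allow a loop at the root, counted once in the degree. The bounds \eqref{eq:basic} and Lemma~\ref{lem:explore} still apply. We work with the frog model itself, so the root has exactly one frog, and $X$ is independent of it.

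\begin{prop}\label{prop:linear}
Suppose that for some $L$, the bound \eqref{eq:fast} holds for all large $n$ and all $x$ with $|x|>r_n+L_n$. Then with probability at least $1-Ce^{-ct}$, we have $B(\rt,ct)\subseteq I_t$, and at least $ct$ distinct frogs visit $\rt$ by time $t$.
\end{prop}

We assume this hypothesis until the proposition is proved. First we find a dense set of places from which the process spreads linearly in most directions.

\begin{lemma}\label{lem:fertile}
There are integers $r$ and $C_1$, and a random set of \emph{fertile} vertices determined by the frogs away from $\rt$, with the following properties.
\begin{enumerate}[(i)]
\item If $y$ is fertile and $B(y,r)\subseteq I_t$, then $P_y[\tau(X_s)\le t+C_1(s+1)]\ge1/2$ for each $s\geq 0$.
\item If $w\colon G\to[0,1]$ is deterministic and finitely supported with total mass $m$, then the infertile vertices carry mass at least $m/8$ with probability at most $Ce^{-cm}$.
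\end{enumerate}
\end{lemma}

\begin{proof}
For a large constant $u_0$ and $u\geq 0$, put
\[
 n(u)=\bigl\lfloor\tfrac34\log_2(u+u_0)\bigr\rfloor,\qquad\ell_u=r_{n(u)}+L_{n(u)},\qquad r=r_{n(0)}.
\]
Let $a_n(x)=0$ if $|x|>r_n+L_n$ and $x$ is $n$-fast, and let $a_n(x)=1$ otherwise. For a constant $H\geq 1$, define
\[
 b_u=\sum_{n=n(0)}^{n(u)}2^na_n,\qquad F=\sum_{u\ge0}\Bigl(Q^ua_{n(u)}+(Q^ub_u-H)^+\Bigr).
\]
Note that $b_u\le2(u+u_0)$. Call $y$ fertile if $F(y)\le1/4$.

To prove (i), let $y$ be fertile and fix $s$. With $P_y$-probability at least $1/2$,
\[
 a_{n(u)}(X_u)=0\text{ for all }u\qquad\text{and}\qquad\sum_{u\le s}b_u(X_u)\le4(H+1)(s+1).
\]
On this event, let $k_u$ be the least $k\ge n(0)$ such that $a_n(X_u)=0$ for all $n\in[k,n(u)]$. Then $2^{k_u}\le2^{n(0)}+2b_u(X_u)$. Put $m_u=\max_{u\le v\le s}(k_v-(v-u))$. Since $n(u+1)\le n(u)+1$, we have
\[
 k_u\le m_u\le n(u),\qquad m_0=n(0),\qquad m_{u+1}\le m_u+1.
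\]
So $X_u$ is $m_u$-fast, and $B(X_u,r_{m_u})$ wakes $B(X_{u+1},r_{m_{u+1}})$ in time $2^{m_u}L$ without help from the root. The total time is at most $2L\sum_{u\le s}2^{k_u}\le C_1(s+1)$.

For (ii), let $\bar a_n(x)=a_n(x)\1\{|x|>r_n+L_n\}$, and define $\bar b_u$ and $\bar F$ from $\bar a_n$ by the same formulas. Set
\[
 \Delta(y,v)=\sum_{u\ge0}3(u+u_0)\,Q^u\bigl(y,B(v,\ell_u)\bigr).
\]
Changing the frogs at $v$ changes $\bar F(y)$ by at most $\Delta(y,v)$, and $F(y)\le\bar F(y)+\Delta(y,\rt)$. As an operator on $\ell^2(G)$, the $u$th term of $\Delta$ has norm at most $\beta_u=3(u+u_0)d^{\ell_u+1}\rho^u$. Since $\ell_u=O(u^{3/4})$, the sum $\beta=\sum_u\beta_u$ is finite.

By \eqref{eq:fast}, we can fix $u_0$ so large that for every $y$,
\[
 \sum_u\E Q^u\bar a_{n(u)}(y)\le8\sum_u(u+u_0)^{-9/8}\le\frac1{256}\qquad\text{and}\qquad\sup_u\E\bar b_u(y)\le1.
\]
The variance bound in \eqref{eq:bdd} gives $\E(Q^u\bar b_u(y)-H)^+\le\beta_u$, and this expectation vanishes if $2(u+u_0)\le H$. So we can then fix $H$ such that $\E\bar F(y)\le1/128$ for all $y$.

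Let $Y=\sum_yw(y)\bar F(y)$ and $c_v=\sum_yw(y)\Delta(y,v)$. Then $\sum_vc_v^2\le\beta^2m$. If the infertile vertices carry mass at least $m/8$, then $Y\ge m/32-\beta\sqrt m$, which exceeds $\E Y+m/64$ for large $m$. Apply the tail bound in \eqref{eq:bdd} to the partial sums over $u$ and take a monotone limit.
\end{proof}

The flow of frogs to a vertex is measured by the potential
\[
 W_t(x)=E_x\#\{u\ge0:u+\tau(X_u)\le t\}=\sum_{y\in I_t}\ \sum_{u=0}^{t-\tau(y)}Q^u(y,x).
\]
It is nondecreasing in $t$, and for any stopping time $\sigma$ of $X$,
\begin{equation}\label{eq:super}
 W_{t+s}(x)\ge E_x[W_t(X_\sigma);\,\sigma\le s].
\end{equation}
Vertices of high potential are rarely left unvisited.

\begin{lemma}\label{lem:missed}
Let $\kappa=p(1-\rho)/4$.
\begin{enumerate}[(i)]
\item For any finite set $S$, deterministic times $(t_v)_{v\in S}$, and $\lambda>0$,
\[
 \P\bigl[W_{t_v}(v)\ge\lambda\text{ and }\tau(v)>t_v\text{ for all }v\in S\bigr]\le e^{-\kappa\lambda|S|}.
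\]
\item Fix $\lambda$ with $e^{-\kappa\lambda}\le d^{-r-1}/16$. Call a pair $(y,t)$ \emph{missed} if some $v\in B(y,r)$ has $W_t(v)\ge\lambda$ and $\tau(v)>t$. Let $w(y,t)\ge0$ be deterministic and finitely supported, with total mass $m$ and with $\sum_tw(y,t)\le1$ for all $y$. Then the missed pairs carry mass at least $m/8$ with probability at most $e^{-cm}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\sum_{v,v'\in S}g(v,v')\le|S|/(1-\rho)$, the set $S'$ of $v\in S$ with $\sum_{v'\in S}g(v,v')\le2/(1-\rho)$ has at least $|S|/2$ elements. For a visited vertex $y$, start a walk from $y$ at time $\tau(y)$, and count its visits to vertices $v\in S'$ at times at most $t_v$. Let $\psi(y)$ be the probability that this count is positive. By the strong Markov property, its mean is at most $2\psi(y)/(1-\rho)$. Summing over $y$,
\[
 \sum_y\psi(y)\ge\frac{1-\rho}2\sum_{v\in S'}W_{t_v}(v).
\]
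On the event in (i), the right side is at least $(1-\rho)\lambda|S|/4$, and yet no frog makes such a visit. Lemma~\ref{lem:explore} gives (i).

For (ii), let $w'(v,t)=d^{-r-1}\sum_{y\in B(v,r)}w(y,t)$, which has total mass at most $m$. Put
\[
 Z_v=\sum_tw'(v,t)\1\{W_t(v)\ge\lambda,\ \tau(v)>t\}\in[0,1].
\]
Expanding the product and applying (i) to each term,
\[
 \E2^{\sum_vZ_v}\le\E\prod_v(1+Z_v)\le\prod_v\Bigl(1+e^{-\kappa\lambda}\sum_tw'(v,t)\Bigr)\le\exp(d^{-r-1}m/16).
\]
The event in (ii) implies $\sum_vZ_v\ge d^{-r-1}m/8$. Since $\log2>1/2$, Markov's inequality completes the proof.
\end{proof}

Let $C_2=4d(C_1+1)+1$. Say that $x$ is \emph{supplied from time $t$} if $W_{t+C_2m}(x)\ge m$ for all integers $m\ge1$.

\begin{lemma}\label{lem:supply}
Let $\sigma$ be a stopping time. Suppose that with $P_x$-probability at least $1/2$, we have $\sigma\le s$, the vertex $X_\sigma$ is fertile, and $B(X_\sigma,r)\subseteq I_t$. Then $x$ and its neighbors are supplied from time $t+s$.
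\end{lemma}

\begin{proof}
Let $t'=t+s+4dm(C_1+1)$. By Lemma~\ref{lem:fertile}(i), for each $0\leq u<4dm$ we have $\sigma+u+\tau(X_{\sigma+u})\le t'$ with $P_x$-probability at least $1/4$. So $W_{t'}(x)\ge dm$. By \eqref{eq:super}, each neighbor $x'$ has $W_{t'+1}(x')\ge m$.
\end{proof}

We next pass a supply along a geodesic. Such a cascade is used on trees in \cite{HJJ4}, where its stages take place in disjoint subtrees. Here the stages overlap. To control this, each stage works on the boundary of a region that grows with all the effort spent so far, much as in internal diffusion limited aggregation \cite{LBG}. No vertex can then be blamed for more than a bounded amount of delay.

\begin{lemma}\label{lem:cascade}
Let $\dist(x,z)=n$. For all integers $t_0\geq 0$ and $M\ge1$,
\[
 \P\bigl[x\text{ is supplied from time }t_0,\ \tau(z)>t_0+C(M+n)\bigr]\le C^{n+1}e^{-cM}.
\]
\end{lemma}

\begin{proof}
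Fix a geodesic $x=x_0,\dots,x_n=z$, and let the constant $A$ be a large multiple of $4C_2$. We run stages $j=0,\dots,n-1$. At the start of stage $j$, the numbers $N_0,\dots,N_{j-1}$ and a time $t_j$ have been fixed. We then try the values $N_j=2,4,8,\dots$ in turn. For each trial, define
\[
 \phi=\sum_{i\le j}N_i\,g(x_i,\cdot),\qquad s_j=\Bigl\lceil\sum_{i\le j}N_i\rho^{(j-i)/2}\Bigr\rceil,\qquad\sigma=\min\{u:\phi(X_u)\le1\}.
\]
Let $\nu$ be the law of $X_\sigma$ under $P_{x_j}$. The function $\phi$ is positive and superharmonic, and the set $\{\phi>1\}$ is finite and contains $x_j$. Hence $\nu$ is finitely supported, and
\begin{equation}\label{eq:nu}
 \nu(y)\le g(x_j,y),\qquad 1/d<\phi(y)\le1\quad\text{whenever }\nu(y)>0.
\end{equation}
The \emph{deadline} of the trial is $D=t_j+As_j$. The trial \emph{succeeds} if
\[
 \nu\{y:y\text{ is fertile and }B(y,r)\subseteq I_D\}\ge5/8.
\]
At the first success, we fix $N_j$ and $s_j$, set $t_{j+1}=t_j+2As_j$, and go to the next stage.

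\emph{Step 1: one trial.} Suppose that $x_i$ is supplied from time $t_i$ for each $i\le j$. We claim that if the trial succeeds, then $x_{j+1}$ is supplied from time $t_{j+1}$, and that if it fails, then
\begin{equation}\label{eq:blame}
 \nu\{y:y\text{ is infertile or }(y,D)\text{ is missed}\}\ge1/4.
\end{equation}

Let $q=As_j/4$. If $A$ is large, then whatever the value of $s_j$,
\begin{equation}\label{eq:tail}
 Q^q\phi(x_j)\le\frac1{1-\rho}\sum_{i\le j}N_i\rho^{\max(q,\,j-i)}\le\frac{\rho^{q/2}s_j}{1-\rho}\le\frac1{16d}.
\end{equation}
In particular $P_{x_j}[\sigma>q]\le P_{x_j}[\phi(X_q)>1]\le1/8$. The claim about success now follows from Lemma~\ref{lem:supply}.

For the claim about failure, put $t=t_j+As_j/2$ and $\lambda'=(1-\rho)A/(2C_2)$. For $i\le j$,
\[
 t-t_i\ge\frac A2(s_i+\dots+s_j),\qquad(1-\rho)\phi(x_i)\le\sum_{l\le j}N_l\rho^{|l-i|}\le s_i+\dots+s_j.
\]
Since $x_i$ is supplied, $W_t(x_i)\ge\lambda'\phi(x_i)$. The function $\phi$ is harmonic off $\{x_0,\dots,x_j\}$. Let $\zeta$ be the hitting time of this set. Then \eqref{eq:super} and optional stopping give, for every $y$,
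\[
 W_{t+q}(y)\ge\lambda'E_y[\phi(X_\zeta);\,\zeta\le q]\ge\lambda'\bigl(\phi(y)-Q^q\phi(y)\bigr).
\]
As $Q^q\phi$ is nonnegative and superharmonic, its mean under $\nu$ is at most $Q^q\phi(x_j)$. By \eqref{eq:tail} and \eqref{eq:nu}, the vertices $y$ with $W_{t+q}(y)\ge\lambda'/(2d)$ therefore have $\nu$-measure at least $7/8$. For these $y$ and all $v\in B(y,r)$, another use of \eqref{eq:super} gives $W_D(v)\ge d^{-r}\lambda'/(2d)\ge\lambda$, if $A$ is large. So either $B(y,r)\subseteq I_D$ or $(y,D)$ is missed. When the trial fails, \eqref{eq:blame} follows.

\emph{Step 2: many failures.} Fix $j<n$ and nonnegative integers $f=(f_0,\dots,f_j)$. Let $\mathcal H_f$ be the event that $x_0$ is supplied from time $t_0$, each stage $i<j$ has exactly $f_i$ failures, and the first $f_j$ trials of stage $j$ fail. The value $N$ tried, the measure $\nu$, and the deadline $D$ of each of these trials depend only on $f$. Define deterministic weights
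\[
 w(y,t)=\sum_{\text{failed trials}}\frac N2\,\nu(y)\1\{D=t\}.
\]
Their total mass is $m=\sum_{i\le j}(2^{f_i}-1)$.

We claim that $\sum_tw(y,t)\le1$ for every $y$. Consider the last failed trial with $\nu(y)>0$, and its function $\phi=\sum_iN_ig(x_i,\cdot)$. Up to and including that trial, the values of $N/2$ from the failures in stage $i$ sum to less than $N_i$. By \eqref{eq:nu}, we get $\sum_tw(y,t)\le\phi(y)\le1$.

On $\mathcal H_f$, Step~1 and induction show that every failed trial satisfies \eqref{eq:blame}. So either the infertile vertices or the missed pairs carry mass at least $m/8$. Lemmas~\ref{lem:fertile}(ii) and~\ref{lem:missed}(ii) give $\P[\mathcal H_f]\le Ce^{-2cm}$ for some $c>0$. The sum of these probabilities over all $f$ with $m\ge M$ is at most
\[
 Ce^{-cM}\sum_{j<n}\Bigl(\sum_{a\ge0}e^{-c(2^a-1)}\Bigr)^{j+1}\le C^{n+1}e^{-cM}.
\]

Suppose that $x_0$ is supplied from time $t_0$ and none of these events occurs. Then every stage ends, and $\sum_jN_j\le2(M+n)$. Hence $t_n\le t_0+C(M+n)$, and $z$ is supplied from time $t_n$. So $W_t(z)\ge M$ at a deterministic time $t=t_0+C'(M+n)$. By Lemma~\ref{lem:missed}(i), the probability that this holds and $\tau(z)>t$ is at most $e^{-\kappa M}$.
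\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Let $Y$ be the set of vertices $y$ such that the initial frog visits all of $B(y,r)$ in its first $k$ steps. We first show that $|Y|\ge ck$ with probability at least $1-Ce^{-ck}$. Any ball of radius $r$ is covered by a path of length $q=2d^{r+1}$ from its center. Each time the frog first reaches a distance from $\rt$ that is a multiple of $q+1$, it follows such a path with conditional probability at least $d^{-q}$, finishing before it reaches the next multiple. By \eqref{eq:basic}, its distance at time $k$ is at most $c'k$ with probability at most $d^{c'k+1}\rho^k$, which is exponentially small for small $c'$. A binomial tail bound gives the claim.

The set $Y$ is independent of the fertile set. By Lemma~\ref{lem:fertile}(ii) with $w=\1_Y$, it contains a fertile vertex $x$ with probability at least $1-Ce^{-ck}$. This $x$ lies in $B(\rt,k)$, and it is supplied from time $k$ by Lemma~\ref{lem:supply} with $\sigma=0$. Now apply Lemma~\ref{lem:cascade} to each of the at most $d^{2k+2}$ pairs $x,z\in B(\rt,k)$, with $M$ a large multiple of $k$. We obtain
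\[
 \P[B(\rt,k)\subseteq I_{Ck}]\ge1-Ce^{-ck}.
\]

The number of vertices with a frog whose path hits $\rt$ within $k$ steps is a sum of independent indicators. Its mean is at least $p(1-\rho)\sum_y\sum_{j<k}Q^j(y,\rt)=p(1-\rho)k$, so it is at least $ck$ with probability at least $1-Ce^{-ck}$. These vertices lie in $B(\rt,k)$. On the event above, each of them sends a frog to the root by time $Ck+k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since (b) implies $V_\infty=\infty$ a.s., the two cases exclude each other. If $\P[A(X)=G]=0$, then (a) holds by Proposition~\ref{prop:transient}. Otherwise $A(X)=G$ a.s.\ by Lemma~\ref{lem:01}. Then $h_L(\rt,z)\to1$ a.s.\ for each $z$, so \eqref{eq:criterion} holds for large $L$. Propositions~\ref{prop:criterion} and~\ref{prop:linear} give (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:open}]
For large $n$, the graphs $G_n$ and $G$ have the same degree, and we can use the same $\rho$ and $p$ for all the models. So the same $R$ and $\delta$ serve in Proposition~\ref{prop:criterion}. By the previous proof, \eqref{eq:criterion} holds for $G$ and $\pi$ with some $L$. The probability in \eqref{eq:criterion} depends only on a ball of finite radius, and it is continuous in $\pi$ for the total variation distance. On the integers, weak convergence implies convergence in total variation. Hence \eqref{eq:criterion} holds for $G_n$ and $\pi_n$ when $n$ is large, and Propositions~\ref{prop:criterion} and~\ref{prop:linear} apply.
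\end{proof}

\section{Applications of the main theorems}

\begin{proof}[Proof of Corollary~\ref{cor:poisson}]
The model is dominated by the branching random walk in which every step of every particle creates $\Poi(\mu)$ new particles. Thus $\E V_\infty\le\sum_n(1+\mu)^n\rho^n$, which is finite for small $\mu$.

Next, take $R$ and $\delta$ from Proposition~\ref{prop:criterion} with $p=1/2$. For large $\mu$, with probability greater than $1-\delta$, every vertex of $B(\rt,R)$ has a frog whose first step is to each of its neighbors. On this event $h_L(\rt,z)=1$ for all $z\in B(\rt,R)$ and $L\geq R$. So \eqref{eq:criterion} holds, and the model is recurrent.

The model is stochastically increasing in $\mu$, and the set of recurrent densities is open by Theorem~\ref{thm:open}. It is therefore an interval $(\mu_c,\infty)$ with $0<\mu_c<\infty$. Theorem~\ref{thm:main} gives the rest.
\end{proof}

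\begin{proof}[Proof of Corollary~\ref{cor:tree}]
Suppose that (b) holds on the regular tree, so that \eqref{eq:fast} holds there. Adding a loop at the root of $\TT_b$ gives a nonamenable $(b+1)$-regular graph. If $|x|>r_n+L_n$, then $x$ is $n$-fast in this graph with the same probability as in the regular tree. So Proposition~\ref{prop:linear} applies. Erasing the loop steps yields the frog model on $\TT_b$ and only speeds up the frogs. This proves (b) on $\TT_b$.

Suppose instead that (a) holds on the regular tree, and let $q_k=\E h(\rt,z)$ there for $|z|=k$. There are at least $b^k$ such vertices $z$, each with $g(\rt,z)\ge b^{-k}$. Hence $\sum_kq_k<\infty$ by Proposition~\ref{prop:transient}.

Now let $z\in\TT_b$ have $|z|=k+1$. If $\tau(z)\le t$, follow a chain of least duration from $\rt$ to $z$, and let $s<t$ be the last time it is at the root. After time $s$ it stays in the branch containing $z$. It uses only one frog that is at the root at time $s$, together with frogs still asleep at that time. Given the history up to time $s$, each frog at the root starts such a chain with probability at most $q_k$. Therefore $\P[\tau(z)\le t]\le q_k\E V_t$. A walk from $z$ makes $Cb^{-|z|}$ expected visits to the root, so
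\[
 \E V_t\le C+C\sum_{k\ge0}\min(1,\,q_k\E V_t).
\]
Each $\E V_t$ is finite, and $\sum_k\min(1,q_ku)=o(u)$ as $u\to\infty$. Hence $\E V_t$ is bounded in $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pgf}]
By \cite{JJ2}, if $\pi\pgfprec\pi'$, then $\P[V_\infty=\infty]$ is at least as large for $\pi'$ as for $\pi$. Combine this with Theorem~\ref{thm:main} and Corollary~\ref{cor:tree}. For the last statement, $\Poi(k)\pgfprec\delta_k$ by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:girth}]
If the model on the tree is transient, there is nothing to prove. Otherwise it is recurrent. A sequence of counterexamples with girth tending to infinity would converge locally to the tree, contradicting Theorem~\ref{thm:open}.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
The frogs at different vertices are independent. So $f(x)$ has a Hoeffding decomposition $f(x)=\sum_Sf_S(x)$, indexed by the finite nonempty sets $S\subset G$. Here $f_S(x)$ is the orthogonal projection of $f(x)$ onto the functions that depend only on the frogs in $S$ and are orthogonal to all functions of the frogs in any proper subset of $S$. Define $a(x,y)\geq 0$ by
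\[
 a(x,y)^2=\sum_{S\ni y}\frac{\E f_S(x)^2}{|S|}.
\]
This function is invariant under the diagonal action, and $\sum_ya(x,y)^2=\|f\|^2$. By orthogonality and Minkowski's inequality,
\[
 \|Qf\|^2=\sum_y\sum_{S\ni y}\frac1{|S|}\E\Bigl(\sum_xQ(\rt,x)f_S(x)\Bigr)^2\le\sum_y\Bigl(\sum_xQ(\rt,x)a(x,y)\Bigr)^2.
\]
By mass transport, the right side equals
\[
 \sum_y\Bigl(\sum_xQ(y,x)a(x,\rt)\Bigr)^2\le\rho^2\sum_xa(x,\rt)^2.
\]
A second mass transport shows that the last sum is $\|f\|^2$.
\end{proof}

\end{document}
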